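\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{latexsym}\usepackage{amsfonts}\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}

\begin{document}

\title[Ovals integrable by quadratures]{Ovals of high degree integrable by
quadratures \\ in even-dimensional spaces are swept out \\ by Archimedean
varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We describe the bounded domains in $\R^{2k}$, with smooth connected algebraic
boundaries of sufficiently high degree, for which the volumes cut off by
parallel hyperplanes can be expressed by quadratures. Their boundaries are
exactly the one-parameter families of varieties satisfying an analogue of
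Archimedes' theorem on sphere sections. In $\R^4$ they are families of
two-dimensional ellipsoids.
\end{abstract}

\maketitle

\section{Introduction}

By Newton's Lemma XXVIII \cite{Newton}, the area of a segment of a smooth plane
oval is never an algebraic function of the cutting line. Answering a question
of Arnold \cite{Arprob}, Vassiliev \cite{Vas} proved the same for all smooth
bounded domains in even-dimensional spaces. In odd dimensions ellipsoids are
algebraically integrable by Archimedes' theorem. Shan \cite{Shan}, using
\cite{KMY}, has recently shown that no other smooth convex body is.

Although the area of a segment of an algebraic plane oval is transcendental, it
is found by one quadrature: it is an Abelian integral. The same is true for
bodies of revolution in $\R^{2k}$. One slices such a body into odd-dimensional
balls, applies Archimedes' theorem to each slice, and integrates once. So
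Vassiliev's theorem leaves open the question of which even-dimensional bodies
can be measured by quadratures. This question contains the even-dimensional
part of the problem on bodies with algebraic section function, see
\cite{survey}, \cite{Agr}.

We prove that in every even dimension, once the degree of the boundary is high
enough, such a slicing is the only possible reason for integrability by
quadratures. This integrability is equivalent to the finiteness of a reflection
group, so we also obtain a description of the boundaries of high degree whose
hyperplane sections have finite monodromy. Non-singular complex threefolds with
finite monodromy are listed in \cite{Lv}. Here the dimension is arbitrary, and
so are the singularities in the complex domain.

Besides Picard--Lefschetz theory, the proof uses an arithmetic argument. A
hypersurface of high degree carries polynomials of low degree with zeros of
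high order. We integrate them along a vanishing cycle, and compare the result
modulo large primes with Eisenstein's theorem on algebraic power series.

\subsection{Definitions and main theorem}

Throughout the paper $n\ge 4$ is even, $d=n-1$, and $D\subset\R^n$ is a bounded
domain with connected $C^\infty$-smooth semialgebraic boundary. Such a boundary
is analytic, and its Zariski closure $A\subset\CC P^n$ is an irreducible
hypersurface \cite{BCR}. Let $V(\xi,t)$ be the volume of
$D\cap\{\xi\cdot x\le t\}$.

A function of $t$ is {\em expressible by quadratures} if it can be obtained
from rational functions by finitely many arithmetic operations, solutions of
algebraic equations, integrations and exponentiations. The domain $D$ is {\em
integrable by quadratures} if, for almost every $\xi$, the function
$V(\xi,\cdot)$ is expressible by quadratures on each interval between critical
values of $\xi\cdot x$ on $\partial D$.

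Call an irreducible variety $Y\subset\CC P^n$ of dimension $m\ge2$ {\em
non-degenerate} if some linear function has a Morse critical point on the
smooth part of $Y\cap\CC^n$. For instance, $A$ is non-degenerate. Let
$\tilde Y\to Y$ be a resolution of singularities, and $\tilde Y_X$ the preimage
of a hyperplane $X$. This preimage is smooth for general $X$, and has a single
non-degenerate singular point for a general tangent hyperplane. The spheres
contracting to such points define the {\em vanishing cycles} in
$H_{m-1}(\tilde Y_X;\Q)$. Up to sign, they form one orbit of the monodromy
group. Let $W(Y)$ be the group generated by their Picard--Lefschetz operators
$\gamma\mapsto\gamma\pm\langle\gamma,\delta\rangle\delta$. For odd $m$ these
operators are reflections.

\begin{definition} \rm
A non-degenerate variety of even dimension is {\em Archimedean} if its
vanishing cycles are equal to zero in $H_{m-1}(\tilde Y_X;\Q)$.
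\end{definition}

By Lemma \ref{arch} below, this means that the integral of some non-zero
rational $m$-form over a small cap of $Y$ is a polynomial in the height of the
cap, as in Archimedes' theorem. In particular, the property does not depend on
the resolution.

\begin{theorem}
\label{mainth} For every even $n\ge4$ there is a number $C(n)$ such that, if
$\deg A>C(n)$, the following conditions are equivalent:

{\rm (a)} the domain $D$ is integrable by quadratures;

{\rm (b)} the reflection group $W(A)$ is finite;

{\rm (c)} there is a real rational map of $A$ onto a curve, whose general fiber
is an Archimedean variety.

\noindent The fibers in {\rm (c)} can be chosen of degree at most $C(n)$.
\end{theorem}

\begin{theorem}
\label{four} Let $n=4$ and $\deg A>C(4)$. Then $D$ is integrable by quadratures
if and only if there is a real rational map of $A$ onto a curve, whose general
fiber is a smooth quadric surface. In this case the map is regular on
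$\partial D$, and all but finitely many of its non-empty level sets in
$\partial D$ are two-dimensional ellipsoids.
\end{theorem}

\begin{remark} \rm
1. The implications (c) $\Rightarrow$ (a) $\Leftrightarrow$ (b) hold in all
degrees. The main assertion is (a) $\Rightarrow$ (c). It is false without a
restriction on the degree: the ovals of smooth cubic hypersurfaces in $\R^4$
are counterexamples, see \S\ref{r4}.

2. Instead of (a) it is enough to assume that the volumes of small caps are
expressible by quadratures for a set of directions of positive measure, see
Proposition \ref{equiv}. In particular, (c) holds for all our domains of high
degree whose section function $\partial V/\partial t$ is algebraic in $t$.

3. We do not compute $C(n)$, and do not list the exceptional domains of degree
at most $C(n)$. Nor do we classify Archimedean varieties of dimension greater
than two. They need not be quadrics, see \S\ref{herm}.
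\end{remark}

\section{Two main examples}

\subsection{Bodies of revolution}

Let $D\subset\R^3\times\R$ be given by the inequality $|x'|\le r(y)$, where
$r$ is algebraic, and let $\xi=(\xi',\xi_4)$ with $|\xi'|=1$. Put
$z=t-\xi_4y$. If $|z|<r(y)$, then the hyperplane $\xi\cdot x=t$ cuts from the
ball over the point $y$ a segment of volume
$$\frac{\pi}{3}\,(r(y)+z)^2\,(2r(y)-z).$$
The volume of a small cap of $D$ is the integral of this expression over $y$,
taken between two roots of the equation $z=-r(y)$. The integrand is a cubic
polynomial in $t$. Hence $\partial^4V/\partial t^4$ consists of boundary terms
only, and is algebraic.

The same happens in all even dimensions. The fibers in Theorem \ref{mainth}(c)
are here even-dimensional quadrics. They are Archimedean because their smooth
hyperplane sections have no odd-dimensional homology.

\subsection{Invariant bodies of Hermitian matrices}
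\label{herm}

Identify $\R^8$ with the space of traceless Hermitian $3\times3$ matrices $x$,
and define $D$ by
$$\mathrm{tr}\,x^2+\varepsilon(\det x)^{2k}\le1 .$$
For small $\varepsilon>0$ this is a smooth convex body of degree $6k$. The
functions $\mathrm{tr}\,x^2$ and $\det x$ map its boundary onto a curve. The
general fibers are adjoint orbits of $SU(3)$, that is, six-dimensional flag
manifolds.

By Harish-Chandra's formula \cite{HC}, the stationary phase expansion of the
Fourier transform of the invariant volume form of such an orbit consists of its
leading terms only. So the invariant volume of a small cap is proportional to
the cube of its height, and the orbits are Archimedean by Lemma \ref{arch}.
Thus $D$ is integrable by quadratures.

\section{Proof of the main theorem}

\subsection{On integrals along vanishing cycles}

We use the following known facts.

\begin{prop}
\label{facts} 1. The monodromy representation in the rational homology of a
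smooth projective family over a smooth algebraic base is completely reducible.
The identity component of the Zariski closure of its image is a semisimple
group {\rm \cite[4.2.6, 4.2.9]{Del}}.

2. Integrals of rational forms along flat families of cycles in an algebraic
family of varieties have moderate growth. Hence such an integral is algebraic
if it has finitely many branches {\rm \cite{Nil}}.

3. If a solution of a linear differential equation over $\CC(t)$ is expressible
by quadratures, then the monodromy group acting on the span of its branches has
a solvable subgroup of finite index {\rm \cite{Kh}}.

4. {\rm (Eisenstein's theorem.)} The Taylor coefficients of a holomorphic germ
of an algebraic function of several variables lie in a finitely generated
subring of $\CC$.
\end{prop}

Let $Y$ be a non-degenerate variety of dimension $m$, and $x_0$ a Morse
critical point of $\xi_0\cdot x$ on $Y$. For $\xi$ close to $\xi_0$, denote by
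$x(\xi)$ the neighboring critical point and by $h(\xi)$ its critical value.
Choose local coordinates $z$ on $Y$, algebraic in $x$ and $\xi$, in which the
function $\ell=\xi\cdot x-h(\xi)$ equals $\frac12\sum z_i^2$. For a holomorphic
$m$-form $\zeta=\sum a_\alpha z^\alpha\,dz$ put
\begin{equation}
\label{gj} g_j(\zeta)=\sum_{|\alpha|=j}a_{2\alpha}\prod_i(2\alpha_i-1)!!\ ,
\end{equation}
and $g_j=0$ for $j<0$. This is the Gaussian mean of the terms of degree $2j$.
The integral of $\zeta$ over the {\em cap}, i.e. over the ball bounded by the
vanishing sphere in $\{\xi\cdot x=t\}$, is
\begin{equation}
\label{cap} N_\zeta(\xi,t)=(2\pi)^{m/2}\sum_{j\ge0}g_j(\zeta)\,
\frac{(t-h(\xi))^{j+m/2}}{\Gamma(j+m/2+1)} .
\end{equation}
In particular, up to a common sign the numbers $g_j$ do not depend on the
choice of $z$. Differentiation with respect to the parameters gives
\begin{equation}
\label{moment} \partial_{\xi_i}N_\zeta=-\partial_tN_{x_i\zeta}.
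\end{equation}
Integration by parts gives, for any $(m-1)$-form $\gamma$ and any $j\in\Z$,
\begin{equation}
\label{stokes} g_j(d\gamma)=g_{j+1}(d\ell\wedge\gamma),\qquad
g_{j+1}(\ell\zeta)=(j+m/2)\,g_j(\zeta).
\end{equation}
The pairs $(x_0,\xi_0)$ form an irreducible variety. So for rational $\zeta$
the germs $N_\zeta$ at different pairs are analytic continuations of one
another, up to sign.

Suppose that $\zeta$ is rational and has poles on $\tilde Y$ only over the
hyperplane at infinity, of orders at most $c$, where $c\ge1$. Then the form
$\zeta/(\xi\cdot x-t)^c$ is regular on $\tilde Y\setminus\tilde Y_X$, where
$X=\{\xi\cdot x=t\}$, and
\begin{equation}
\label{pure} \partial_t^cN_\zeta=\pm\frac{(c-1)!}{2\pi i}
\int_{\mathrm{tube}(\delta)}\frac{\zeta}{(\xi\cdot x-t)^c}.
\end{equation}
Here $\mathrm{tube}(\delta)$ is the Leray coboundary of the vanishing cycle.
Thus this derivative depends only on the class of $\delta$ in the homology of
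the compact variety $\tilde Y_X$.

The next two lemmas combine the continuation argument of \cite{Vas} with
Deligne's theorem, in the same way as in \cite{Shan}.

\begin{lemma}
\label{nondeg} The intersection form is non-degenerate on the span $E$ of the
vanishing cycles.
\end{lemma}

\noindent {\it Proof.} The group $W(Y)$ is normal in the monodromy group, so
its action on $H_{m-1}(\tilde Y_X;\Q)$ is completely reducible. Hence this
space is the direct sum of the invariants and of the span of the images of all
$w-1$, $w\in W(Y)$. The first summand is $E^\perp$, and by Poincar\'e duality
the second is $E$. \hfill $\Box$

\begin{lemma}
\label{arch} Let $m$ be even. If $Y$ is Archimedean and $\zeta$, $c$ are as in
$(\ref{pure})$, then $N_\zeta$ is a polynomial in $t$ of degree less than $c$.
Conversely, if $\partial_t^cN_\zeta\equiv0$ for some $c$ and some rational form
$\zeta\ne0$, then $Y$ is Archimedean.
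\end{lemma}

\noindent {\it Proof.} The first assertion follows from (\ref{pure}).

In the second one, the sum (\ref{cap}) is finite, so the function
$\partial_tN_\zeta=\int_\delta\zeta/d\ell$ is algebraic in $(\xi,t)$. It is not
identically zero. Suppose that $\delta\ne0$. By Lemma \ref{nondeg} there is a
vanishing cycle $\delta'$ with $\langle\delta,\delta'\rangle\ne0$.

Let $Y^\circ\subset Y\cap\CC^n$ be a smooth Zariski open set on which $\zeta$
is regular and over which the resolution is an isomorphism. A general tangent
hyperplane is transversal to all strata of $Y\setminus Y^\circ$. Hence both
cycles can be realized in $Y^\circ\cap X$, and the Picard--Lefschetz formula
holds in the homology of this variety. Since $m$ is even,
$\langle\delta',\delta'\rangle=0$. So going $k$ times along the loop
corresponding to $\delta'$ adds
$\pm k\langle\delta,\delta'\rangle\int_{\delta'}\zeta/d\ell$ to our function.
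The last integral is a continuation of $\pm\partial_tN_\zeta$ and is therefore
non-zero. We obtain infinitely many branches, a contradiction. \hfill $\Box$

\subsection{Quadratures and the reflection group}

Call a point of $\partial D$ {\em elliptic} if it is a smooth point of $A$ and
the second fundamental form is definite there. For almost every $\xi$, all
critical points of $\xi\cdot x$ on $\partial D$ are smooth points of $A$, are
Morse, and have distinct values. The minimum point is then elliptic.

Let $\omega$ be the restriction of $dx_1\wedge\dots\wedge dx_d$ to $A$. By
Stokes' theorem, $\partial_tV=\pm N_\omega/\xi_n$ for $t$ slightly above the
minimum. Put
$$\Psi=\partial_t^cN_\omega ,$$
where $c$ is so large that (\ref{pure}) holds. Since $d$ is odd, the exponents
in (\ref{cap}) are not integers, and so $\Psi\not\equiv0$.

\begin{prop}
\label{equiv} The following conditions are equivalent:

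{\rm (i)} $D$ is integrable by quadratures;

{\rm (ii)} for $\xi$ in a set of positive measure, $V(\xi,\cdot)$ is
expressible by quadratures slightly above the minimum of $\xi\cdot x$ on
$\partial D$;

{\rm (iii)} $\Psi$ is an algebraic function of $(\xi,t)$;

{\rm (iv)} the group $W(A)$ is finite.
\end{prop}

\noindent {\it Proof.} Obviously (i) implies (ii).

(ii) $\Rightarrow$ (iii). Let $K_0\subset\R$ be a finitely generated field over
which $A$ is defined. Choose a general $\xi_0$ in the given set, with
coordinates algebraically independent over $K_0$. By (\ref{pure}), the branches
of $\Psi(\xi_0,\cdot)$ span a subquotient of the monodromy representation of
the pencil $\{\xi_0\cdot x=t\}$. By items 1 and 3 of Proposition \ref{facts},
the Zariski closure of the monodromy group of this subquotient has an identity
component which is both semisimple and solvable. So this group is finite, and
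$\Psi(\xi_0,\cdot)$ is algebraic.

Divide $\Psi$ by its leading term in $\tau=t-h(\xi)$. We get a power series in
$\tau$ whose coefficients lie in the field of germs $K_0(\xi,x(\xi))$.
Evaluation at $\xi_0$ embeds this field into $\CC$. An algebraic equation for a
power series is a solution of a linear system over the field of its
coefficients, so it can be chosen over this field. Hence the equation found at
$\xi_0$ gives one valid identically in $\xi$.

(iii) $\Rightarrow$ (i). When $t$ passes a Morse critical value, $V$ differs
from its analytic continuation through the upper half-plane by $\pm$ the volume
of the relative vanishing cycle, see \cite[\S3.2]{Vas} and \cite{APLT}. The
$t$-derivative of this volume is a continuation of $\pm N_\omega/\xi_n$. So on
each interval $\partial_t^{c+1}V$ is a sum of branches of $\pm\Psi/\xi_n$, and
$V$ is an iterated integral of an algebraic function.

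(iii) $\Leftrightarrow$ (iv). For $\alpha\in E$ let $\Psi_\alpha$ be the germ
of the integral (\ref{pure}) with $\alpha$ in place of $\delta$. If
$\Psi_\alpha=0$, then continuation along the loop of any vanishing cycle
$\delta'$ gives $\langle\alpha,\delta'\rangle\Psi_{\delta'}=0$. So $\alpha=0$
by Lemma \ref{nondeg}. Therefore $\Psi$ has finitely many branches if and only
if there are finitely many vanishing cycles. This is equivalent to (iv).
Indeed, $W(A)$ permutes the vanishing cycles and fixes $E^\perp$, and a
vanishing cycle is determined up to sign by its reflection. \hfill $\Box$

\begin{prop}
\label{suff} In any degree, condition {\rm (c)} of Theorem \ref{mainth} implies
that $\Psi$ is algebraic.
\end{prop}

\noindent {\it Proof.} Choose a resolution $\tilde A$ on which the given map is
regular. Its general fiber is a resolution of the corresponding fiber in $A$.
Near a general elliptic point the fibers are the level sets
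$F_s=\{\theta=s\}$ of a real rational function $\theta$ with $d\theta\ne0$,
lifted from the curve.

The second fundamental form is definite. Hence $\xi\cdot x$ has a Morse minimum
$h(\xi,s)$ on $F_s$, and $h(\xi,\cdot)$ has a Morse minimum too. By Fubini's
theorem
$$N_\omega(\xi,t)=\int_{s_-}^{s_+}N_{(\omega/d\theta)|F_s}(\xi,t)\,ds,$$
where $s_\pm$ are the two roots of the equation $h(\xi,s)=t$. By Lemma
\ref{arch} the integrand is a polynomial in $t$ of bounded degree, whose
coefficients are algebraic in $(\xi,s)$. After sufficiently many
differentiations in $t$ only boundary terms remain, and they are algebraic.
\hfill $\Box$ \medskip

It remains to deduce (c) from the algebraicity of $\Psi$, which we assume until
the end of \S\ref{fibers}.

\subsection{Reduction modulo primes}

The use of denominators to detect transcendence goes back to Eisenstein; for
periods it is the subject of \cite{Katz}. We need only an elementary form of
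it.

Fix an elliptic point $x_0$ and its conormal $\xi_0$. All numbers $g_j$ are now
taken at $\xi=\xi_0$. We denote by $\Lambda$ a finitely generated subring of
$\CC$ containing $1/2$, which will be enlarged finitely many times before a
prime $p$ is chosen. By Eisenstein's theorem we may assume that it contains the
Taylor coefficients of any given finite collection of algebraic germs. Only
finitely many primes are invertible in such a ring. Applying this to
$\Lambda[1/a]$, we see that
\begin{equation}
\label{zero} \mbox{if $a\in p\Lambda$ for infinitely many primes $p$, then
$a=0$.}
\end{equation}

\begin{lemma}
\label{eis} If $\Lambda$ is large enough, then for any odd prime $p$ and any
polynomial $q\in\Lambda[x_1,\dots,x_n]$ we have
$$g_j(q\omega)\in p\Lambda\qquad\mbox{for all } j\ge p/2+\deg q+c .$$
\end{lemma}

\noindent {\it Proof.} It is enough to consider $q=x^\alpha$. Write
$\Psi=(t-h)^{d/2-c}\,G(\xi,t-h)$. The germs $h$ and $G$ are holomorphic and
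algebraic, so we may assume that their Taylor coefficients lie in $\Lambda$. By
(\ref{moment}),
$$\partial_t^{\,c+|\alpha|}N_{x^\alpha\omega}=(-\partial_\xi)^\alpha\Psi .$$
For $\xi=\xi_0$ the right-hand side is a series in half-integer powers of
$t-h(\xi_0)$ with coefficients in $\Lambda$. By (\ref{cap}), the coefficients
of the left-hand side are
$$(2\pi)^{d/2}\,g_j(x^\alpha\omega)/\Gamma(i+1/2),\qquad
i=j+(d+1)/2-c-|\alpha| .$$
For $i>0$ we have $\Gamma(i+1/2)=\sqrt{\pi}\,2^{-i}(2i-1)!!$. After adjoining
$\sqrt\pi\,(2\pi)^{-d/2}$ to $\Lambda$, we get
$g_j(x^\alpha\omega)\in(2i-1)!!\,\Lambda$. Our assumption on $j$ implies that
$2i-1\ge p$. \hfill $\Box$ \medskip

Now let $F\subset A$ be a real subvariety of codimension $e$ which is smooth at
$x_0$, with real local equations $\theta_1=\dots=\theta_e=0$. Since $x_0$ is
elliptic, it is a Morse critical point of $\ell|_F$ as well. By the Morse lemma
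with parameters, we can choose the coordinates $z=(u,w)$ so that
$u=(u_1,\dots,u_e)$ depends on $\theta$ only and $F=\{u=0\}$. Then $w$ is a
system of Morse coordinates on $F$.

Let $J_p$ be the ideal of $\Lambda[[z]]$ generated by $p$ and by the $p$-th
powers of all coordinates. It is invariant under changes of coordinates defined
over $\Lambda$.

\begin{lemma}
\label{prod} If $q\omega\equiv(u_1\cdots u_e)^{p-1}a(w)\,du\wedge dw$ modulo
$J_p$, then
$$g_{j+e(p-1)/2}(q\omega)\equiv((p-2)!!)^e\,g_j(a(w)\,dw)\pmod{p\Lambda},$$
where the right-hand side is computed on $F$.
\end{lemma}

\noindent {\it Proof.} If $2\alpha_i\ge p$, then $(2\alpha_i-1)!!$ is divisible
by $p$. So the sums (\ref{gj}) vanish modulo $p$ on $J_p$. For the remaining
terms the formula follows directly from (\ref{gj}). \hfill $\Box$

\subsection{Construction of the pencil}

Call a point of $A$ {\em generic} if it lies in no proper subvariety defined
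over the field $K_0$. All generic points are conjugate under
$\mathrm{Aut}(\CC/K_0)$, and almost all elliptic points are generic.

For a generic point $x$ and an integer $\kappa>0$, let $S_\kappa(x)$ be the set
of non-constant polynomials $q$ such that $q|_A$ vanishes at $x$ to order at
least $\kappa\deg q$. Let $Z_\kappa(x)$ be the union of the components through
$x$ of the common zero set of $S_\kappa(x)$ in $A$. It increases with $\kappa$,
and its dimension does not depend on $x$.

The next two lemmas are forms of the differentiation argument of Ein, K\"uchle
and Lazarsfeld \cite{EKL}, as developed in \cite{Nak}, \cite{HK} and \cite{AI}.
We include their proofs.

\begin{lemma}
\label{diff} If $\deg q\le k$ and $q|_A$ vanishes at $x$ to order at least
$(\kappa+\kappa')k$, then it vanishes to order at least $\kappa'k$ at all
points of $Z_\kappa(x)$ which are smooth on $A$.
\end{lemma}

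\noindent {\it Proof.} The conditions on $q$ are linear over $K_0(x)$. So we
may assume that $q=Q(x,\cdot)$, where $Q$ is a polynomial on $A\times A$ over
$K_0$ vanishing along the diagonal to order at least $(\kappa+\kappa')k$. Let
${\mathcal Z}$ be the $K_0$-closure of $\{x\}\times Z_\kappa(x)$. A derivative
of $Q$ of order at most $\kappa'k$ in the first argument gives at $x$ either
zero or an element of $S_\kappa(x)$. So it vanishes on ${\mathcal Z}$.

Each component of ${\mathcal Z}$ contains the diagonal and hence dominates the
second factor. Therefore at its general point it is transversal to the slice
$A\times\{y\}$, and the order of $Q$ along it can be measured on this slice.
Thus this order is at least $\kappa'k$. \hfill $\Box$

\begin{lemma}
\label{fibr} If $\dim Z_\kappa(x)=\dim Z_{2\kappa}(x)$, then $Z_\kappa(x)$ is
irreducible, is smooth at $x$, and is the fiber through $x$ of a rational map
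defined over $K_0$.
\end{lemma}

\noindent {\it Proof.} Let $F$ be a component of $Z_\kappa(x)$ of maximal
dimension. It is also a component of the zero set of $S_{2\kappa}(x)$. Choose a
smooth point $y$ of $F$ which lies on no other component of this set and is
generic in $A$; this is possible since $x\in F$. By Lemma \ref{diff},
$S_{2\kappa}(x)\subset S_\kappa(y)$. Hence $Z_\kappa(y)\subset F$, and the
dimensions force $Z_\kappa(y)=F$.

Since $x$ and $y$ are conjugate, $Z_\kappa(x)$ is irreducible and smooth at
$x$. It is defined over $K_0(x)$, so its Chow point is the value at $x$ of a
rational map over $K_0$. We have seen that this map is constant on a dense
subset of $F$. Its fiber is contained in $F$, because $y\in Z_\kappa(y)$ for
all generic $y$. \hfill $\Box$ \medskip

The arithmetic enters in the following lemma. The choice of the polynomial $q$
in its proof resembles the definition of $F$-thresholds \cite{MTW}.

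\begin{lemma}
\label{codim} If $\kappa\ge5$ and $\dim Z_\kappa(x)=\dim Z_{2\kappa}(x)$, then
the codimension $e$ of $Z_\kappa(x)$ in $A$ is at most $1$.
\end{lemma}

\noindent {\it Proof.} Let $e\ge1$, and take $x$ elliptic. Then
$F=Z_\kappa(x)$ is real and smooth at $x$. Choose
$q_1,\dots,q_l\in S_{2\kappa}(x)$ such that $F$ is a component of their common
zero set in $A$. Let $K\supset K_0(x)$ be a finitely generated field containing
their coefficients. Choose a real point $x_0\in F$, close to $x$, which is
generic in $F$ over $K$.

As local coordinates at $x_0$ we take polynomial equations
$\theta_1,\dots,\theta_e$ of $F$ over $K_0(x)$, together with $d-e$ of the
affine coordinates. Denote the latter by $y_j$, and put $v_j=y_j-y_j(x_0)$. By
Lemma \ref{diff} and the choice of the $q_i$, there is a number $c_0$ such that
in the local ring of $x_0$
\begin{equation}
\label{incl} q_i\in(\theta)^{5\deg q_i},\qquad
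(\theta)^{c_0}\subset(q_1,\dots,q_l).
\end{equation}

Enlarge $\Lambda$ so that it contains the coefficients of all $q_i$ and
$\theta_i$, the inclusions (\ref{incl}) hold in $\Lambda[[\theta,v]]$, the
changes between $(\theta,v)$ and $(u,w)$ are defined over $\Lambda$, and the
value of $\omega/dz$ at $x_0$ is invertible in $\Lambda$. We may also assume
that the field of fractions of $\Lambda$ contains $K(x_0)$. The numbers
$y_j(x_0)$ form a transcendence basis of $K(x_0)$ over $K$. Extend the
corresponding partial derivatives $\partial_j$ to the field of fractions of
$\Lambda$. After we invert one more element, they preserve $\Lambda$.

Let $p$ be a large prime. Among the products of the $q_i$ (with repetitions)
which do not belong to $J_p$, take one with the greatest number of factors. Its
degree is at most $e(p-1)/5$, by (\ref{incl}) and because
$(\theta)^{e(p-1)+1}\subset J_p$. Multiply it by a monomial in $\theta$ of the
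greatest degree for which the result stays outside $J_p$. By (\ref{incl}) this
degree is less than $c_0$. We obtain a polynomial $q\notin J_p$ such that
\begin{equation}
\label{degq} \deg q\le e(p-1)/5+O(1),\qquad \theta_iq\in J_p\ \mbox{ for all }i.
\end{equation}

Let $a_\beta$ be the Taylor coefficient of $q$ at
$(\theta_1\cdots\theta_e)^{p-1}v^\beta$. By (\ref{degq}), only these monomials
survive modulo $J_p$. So $a_\beta\notin p\Lambda$ for some $\beta$ with all
$\beta_j<p$. The polynomial $q$ is defined over $K$, and the isomorphism
$K(F)\simeq K(x_0)$ takes $\partial/\partial v_j$ to $\partial_j$. Hence
$\beta!\,a_\beta=\partial^\beta a_0$. The operators $\partial_j$ preserve
$p\Lambda$, so $a_0\notin p\Lambda$.

Since the ideals $(u)$ and $(\theta)$ coincide, it follows that $q\omega$ has
the form required in Lemma \ref{prod}, with $a(0)\notin p\Lambda$. Therefore
$g_{e(p-1)/2}(q\omega)\notin p\Lambda$. By Lemma \ref{eis} and (\ref{degq}),
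$$e(p-1)/2<p/2+e(p-1)/5+O(1).$$
Letting $p\to\infty$ we get $3e/10\le1/2$, so $e=1$. \hfill $\Box$

\begin{prop}
\label{pencil} Put $T=5\cdot2^{d-1}$. If $\deg A>(4T)^d$, then there is a real
rational map $f$ of $A$ onto a smooth projective curve $B$, whose general fiber
is irreducible and has degree at most $(4T)^{d-1}$.
\end{prop}

\noindent {\it Proof.} Suppose that $\dim Z_T(x)\le d-2$. Then two consecutive
numbers among the $d$ dimensions $\dim Z_{5\cdot2^i}(x)$, $0\le i\le d-1$,
coincide, which contradicts Lemma \ref{codim}. So $\dim Z_T(x)\ge d-1$.

The restrictions to $A$ of polynomials of degree at most $k$ form a space of
dimension $\sim k^d\deg A/d!$. Vanishing at $x$ to order $4Tk$ imposes
$\sim(4Tk)^d/d!$ conditions. Hence $S_{4T}(x)$ contains a polynomial $q_0$
which is not zero on $A$. Thus $\dim Z_T(x)=\dim Z_{2T}(x)=d-1$, and Lemma
\ref{fibr} gives the map $f$ with fiber $F=Z_T(x)$.

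By Lemma \ref{diff}, the order of $q_0$ along $F$ is at least $3T\deg q_0$. Let
$k$ be large. Multiplying powers of $q_0$ by bounded powers of a local equation
of $F$, we get for each $j<Tk$ a polynomial of degree at most $k/2$ whose order
along $F$ is exactly $j$. Multiply these by a maximal set of polynomials of
degree at most $k/2$ which are linearly independent on $F$.

No non-trivial combination of the products vanishes along $F$ to order $Tk$.
So, by Lemma \ref{diff}, none vanishes at $x$ to order $2Tk$. Hence
$$Tk\cdot\deg F\cdot\frac{(k/2)^{d-1}}{(d-1)!}\le(1+o(1))\frac{(2Tk)^d}{d!},$$
which gives $\deg F\le(4T)^{d-1}$. \hfill $\Box$

\subsection{The fibers are Archimedean}
\label{fibers}

We will apply Lemmas \ref{eis} and \ref{prod} to a polynomial of order $p-1$
along a fiber. Its leading coefficient will be a high power of a form $U$ of
bounded degree. This power is then removed with the help of the following known
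result.

\begin{prop}[Bernstein, Kashiwara, Malgrange]
\label{bern} Let $Y\subset\CC^{n+1}$ be an irreducible variety, $U$ a
polynomial which is not identically zero on $Y$, and $\Omega$ a regular form of
top degree on the smooth part of $Y$. There are a differential operator
$P_\sigma$ on $\CC^{n+1}$, whose coefficients are polynomials in the
coordinates and in $\sigma$, and a polynomial
$$\chi(\sigma)=\prod_i(H\sigma-k_i),\qquad k_i\in\Z,$$
such that for all holomorphic functions $\psi$ on $\CC^{n+1}$
\begin{equation}
\label{func} \chi(\sigma)\,U^\sigma\psi\,\Omega-U^{\sigma+1}(P_\sigma\psi)\,
\Omega=d\bigl(U^\sigma Q_\sigma\psi\bigr)
\end{equation}
on any smooth affine open subset of $Y\setminus\{U=0\}$. Here $Q_\sigma$ is a
form-valued differential operator with coefficients regular on this subset. The
positive integer $H$ can be chosen to depend only on $n$ and on upper bounds
for $\deg Y$ and $\deg U$.
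\end{prop}

Indeed, $\Omega$ is a section of the direct image in $\CC^{n+1}$ of the
canonical right ${\mathcal D}$-module of the smooth part of $Y$. This direct
image is regular holonomic, and (\ref{func}) is Bernstein's functional equation
\cite{Ber} for this section. By \cite{Kas}, \cite{Mal}, the roots of the
minimal polynomial $\chi$ are determined modulo $\Z$ by the eigenvalues of the
monodromy on the nearby cycles of $U$.

These eigenvalues can be computed on a resolution of $Y$ on which the preimage
of $\mathrm{sing}(Y)\cup\{U=0\}$ has normal crossings. So for $H$ we can take
any common multiple of the multiplicities of the divisor of $U$ there. Finally,
the pairs $(Y,U)$ of bounded degrees form finitely many algebraic families. A
resolution of the generic member of a family serves for an open set of members,
and Noetherian induction gives one $H$ for all of them.

Let $\nu\le(4T)^{d-1}$ be the degree of the general fiber of $f$, and put
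$\rho=\binom{\nu+d}{d}$. Choose the resolution $\tilde A$ so that $f$ is
regular on it.

\begin{lemma}
\label{power} Let $F$ be the fiber over a general point $b_0\in B$, and
$\theta$ a local parameter at $b_0$. There are a form $U$ of degree $\nu$ which
is not zero on $F$, positive integers $a,s$ with $s/a\ge\deg A/(3\rho)$, and a
section $\varphi$ of ${\mathcal O}(a\nu)$ on $\tilde A$, such that
$$\varphi=\theta^s(U^a+O(\theta))\quad\mbox{along }F.$$
\end{lemma}

\noindent {\it Proof.} Project $A$ to $\CC P^d$ from a general point. The fiber
over a general $b\in B$ is mapped birationally onto a hypersurface
$\{\Phi_b=0\}$ of degree $\nu$. The forms $\Phi_b$ span a line subbundle
${\mathcal L}$ of the trivial bundle of all forms of degree $\nu$ on $\CC P^d$,
which has rank $\rho$. The preimages of a general point $y\in\CC P^d$ lie on
$\deg A$ different fibers, and $\Phi_b(y)=0$ for the corresponding points $b$.
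Hence $\deg{\mathcal L}\le-\deg A$.

So the quotient bundle has degree at least $\deg A$, and it contains a
semistable subbundle ${\mathcal E}$ of slope $\mu\ge\deg A/\rho$. Any non-zero
vector in ${\mathcal E}_{b_0}$ is represented by a form $U$ which is not zero
on $F$.

The symmetric power $\mathrm{Sym}^a{\mathcal E}$ is semistable of slope $a\mu$.
For large $a$ and $s=[a\mu/2]$, the bundle
$\mathrm{Sym}^a{\mathcal E}(-(s+1)b_0)$ therefore has no first cohomology. So
$\mathrm{Sym}^a{\mathcal E}$ has a global section with leading term
$\theta^sU^a$ at $b_0$. Since $\Phi_b$ vanishes on the fiber over $b$, this
section defines a section $\varphi$ of ${\mathcal O}(a\nu)$ on $\tilde A$.
\hfill $\Box$

\begin{prop}
\label{null} Let $H$ be the number from Proposition \ref{bern} for degrees at
most $\nu$. If $\deg A\ge6\rho H$, then the general fiber of $f$ is
Archimedean.
\end{prop}

\noindent {\it Proof.} The family of fibers and their hyperplane sections is
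topologically locally trivial over a Zariski open set. So it is enough to
consider the fiber $F$ through a general elliptic point. It is real and has
even dimension $m=d-1$. Take $\theta,U,a,s,\varphi$ from Lemma \ref{power},
with $\theta$ real, and regard $U$ and $\varphi$ as functions on the affine
part of $A$.

The ring $\bigoplus_k H^0(\tilde A,{\mathcal O}(k))$ is a finite module over
the homogeneous coordinate ring of $A$, with the same field of fractions. So
there is a polynomial $r$, not zero on the general fiber $F$, such that every
$r\varphi^i$ is the restriction of a polynomial of degree at most
$ia\nu+O(1)$. By the equation of integral dependence for $\varphi$, all these
polynomials can be chosen over one ring $\Lambda$. Multiplying $r$ by a fixed
polynomial, we may assume that the form $\eta=(r\omega/d\theta)|_F$ is regular
on the smooth affine part of $F$. Let $x_0$ be a general elliptic point of $F$.

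Let $p\equiv1\pmod s$ be a large prime, and put $M=a(p-1)/s$. By our
assumption,
\begin{equation}
\label{small} M\le(p-1)/(2H).
\end{equation}
The polynomial $x^\alpha r\varphi^{(p-1)/s}$ has degree at most
$|\alpha|+M\nu+O(1)$, and is equal to
$\theta^{p-1}(x^\alpha rU^M+O(\theta))$. Lemmas \ref{eis} and \ref{prod} with
$e=1$ give
\begin{equation}
\label{cong} g_j(x^\alpha U^M\eta)\in p\Lambda\qquad\mbox{for }
j\ge|\alpha|+M\nu+c_1,
\end{equation}
where $g_j$ is computed on $F$, and $c_1$ does not depend on $p$ and $\alpha$.

Let $Y\subset\CC^{n+1}$ be the cone over $F$. Write the coordinates in
$\CC^{n+1}$ as $y=(\lambda,\lambda x)$, and let $\hat U=\lambda^\nu U(x)$. Put
$$\Omega=\lambda^{c_1+m/2}\,\eta\wedge d\lambda/\lambda .$$
Increasing $c_1$, we may assume that $\Omega$ is regular on the smooth part of
$Y$. Consider the forms of top degree on $Y$ which are Laurent polynomials in
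$\lambda$ and are regular over $x_0$. Define a linear functional $I$ on them by
$$I(\lambda^{j+m/2}\,\zeta\wedge d\lambda/\lambda)=g_j(\zeta).$$
Then (\ref{cong}) says that for $\sigma=M$
\begin{equation}
\label{ind} I(\phi\,\hat U^\sigma\Omega)\in p\Lambda\qquad
\mbox{for all }\phi\in\Lambda[y].
\end{equation}

The function $L=\lambda\ell$ is linear in $y$. The two identities
(\ref{stokes}) say that $I(d\beta-dL\wedge\beta)=0$ for
$\beta=\lambda^{j+m/2}\gamma\wedge d\lambda/\lambda$ and for
$\beta=\lambda^{j+m/2}\zeta$, respectively. Apply (\ref{func}) to $Y$,
$\hat U$, $\Omega$ and $\psi=\phi e^{-L}$, and multiply the result by $e^L$. We
get, for every integer $\sigma$,
$$\chi(\sigma)\,I(\phi\,\hat U^\sigma\Omega)=I(\phi'\,\hat U^{\sigma+1}\Omega),
\qquad\phi'=e^LP_\sigma(\phi e^{-L}).$$
We may assume that $P_\sigma$ and $L$ are defined over $\Lambda$, so that
$\phi'\in\Lambda[y]$.

Fix an integer $M_1\ge0$ greater than all roots of $\chi$. If $p$ is large and
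$M_1\le\sigma<M$, then by (\ref{small}) every factor $H\sigma-k_i$ lies
strictly between $0$ and $p$. So $\chi(\sigma)$ is prime to $p$, and
(\ref{ind}) descends from $\sigma=M$ to $\sigma=M_1$. The number $M_1$ does not
depend on $p$. Hence by (\ref{zero}) we have $I(\phi\,\hat U^{M_1}\Omega)=0$
for all monomials $\phi$.

Put $\zeta=U^{M_1}\eta$. We have proved that $g_j(x^\alpha\zeta)=0$ for
$j\ge|\alpha|+M_1\nu+c_1$. So there is a number $c_2$ such that every
$N_{x^\alpha\zeta}(\xi_0,t)$ is a polynomial in $t$ of degree less than
$|\alpha|+c_2$. By (\ref{moment}), all $\xi$-derivatives of
$\partial_t^{c_2}N_\zeta$ vanish for $\xi=\xi_0$. This function is holomorphic,
since $m$ is even, and so it is identically zero. By Lemma \ref{arch}, $F$ is
Archimedean. \hfill $\Box$ \medskip

Let $C(n)$ be the greater of $(4T)^{2d}$ and the maximum of $6\rho H$ over
$\nu\le(4T)^{d-1}$. Propositions \ref{equiv} and \ref{suff} give (c)
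$\Rightarrow$ (a) $\Leftrightarrow$ (b). Propositions \ref{pencil} and
\ref{null} give (a) $\Rightarrow$ (c), with the bound on the degree of the
fibers. Theorem \ref{mainth} is proved. \hfill $\Box$

\subsection{Domains in $\R^4$}
\label{r4}

Let $n=4$, and let $F$ be the fiber through a general elliptic point of a map
$f$ as in Theorem \ref{mainth}(c).

\begin{lemma}
\label{kc} The surface $F$ is either a smooth quadric, or a surface of degree
$4$ whose normalization is $\CC P^2$.
\end{lemma}

\noindent {\it Proof.} A simple closed curve homologous to zero separates a
Riemann surface. So the two branches of a general tangent hyperplane section of
$F$ at the point of tangency belong to different components. Hence a general
projection of $F$ to $\CC P^3$ has a two-parameter family of reducible plane
sections. By the Kronecker--Castelnuovo theorem \cite{Cas}, such a surface is
either ruled or a quartic projection of the Veronese surface. In the second
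case we are done.

In the first case $F$ is ruled too. A line on $F$ through an elliptic point
cannot be real, so its conjugate is a second line through this point. Elliptic
points are Zariski dense in $F$. Thus $F$ is doubly ruled and is not a plane,
so it is a smooth quadric. \hfill $\Box$ \medskip

\noindent {\it Proof of Theorem \ref{four}.} Smooth quadric surfaces are
Archimedean, so the condition is sufficient.

Conversely, take $f$ from Proposition \ref{pencil}, so that
$(\deg F)^2<\deg A$. The manifold $\partial D$ lifts to the smooth part of the
normalization of $A$, where it is open and closed in the real locus. We claim
that $f$ is regular on this smooth part. Otherwise $B=\CC P^1$, and all fibers
contain a common curve meeting the smooth part. Take a resolution which is an
isomorphism over the smooth part. Two general fibers cut on its general
hyperplane section linearly equivalent curves $C$, $C'$ with $C\cdot C'\ge1$.
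The Hodge index theorem gives $(C\cdot C')\deg A\le(\deg F)^2$, a
contradiction.

So $F\cap\partial D$ is a regular level set in an orientable manifold, and is
therefore a closed orientable surface. It is open and closed in the real locus
of the normalization of $F$. This normalization cannot be $\CC P^2$, since its
real locus would then be $\R P^2$. By Lemma \ref{kc}, the general fiber is a
smooth quadric. The real locus of such a quadric is connected. If it meets
$\partial D$, then it is contained in $\partial D$, and hence is an ellipsoid.
\hfill $\Box$ \medskip

Finally, let $A$ be a smooth cubic hypersurface $|x|^2+\varepsilon P(x)=1$ in
$\R^4$, where $P$ is a general cubic form and $\varepsilon$ is small. Let $D$
be the domain bounded by its oval. The general hyperplane sections of $A$ are
cubic surfaces, and $W(A)$ is the Weyl group $E_6$. So $D$ is integrable by
quadratures by Proposition \ref{equiv}. On the other hand, by the Lefschetz
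theorem the degree of any surface in $A$ is divisible by $3$. By Lemma
\ref{kc}, condition (c) fails. Thus the restriction on the degree in Theorem
\ref{mainth} cannot be dropped.

\end{document}
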